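\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\title{Visual Splittings and the Coherence of Coxeter Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\addvspace{10pt}\noindent{\bf Proof:}}{$\Box$\par\addvspace{10pt}}
\newcounter{examplenum}
\newenvironment{example}{\addvspace{12pt}\refstepcounter{examplenum}
\noindent{\bf Example \arabic{examplenum}.}}{\par\addvspace{12pt}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\g}[1]{\langle #1\rangle}
\begin{document}
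\maketitle

\begin{abstract}
A group is coherent if its finitely generated subgroups are finitely presented. The coherent right-angled Artin groups were found by Droms in 1987. For Coxeter groups, a criterion has been available in dimension two.

We characterize the coherent Coxeter groups of every dimension. A finitely generated Coxeter group is coherent if and only if it is virtually free-by-nilpotent, and if and only if the normalizer of each finite visual subgroup has vanishing second $L^2$-Betti number. For a right-angled system the criterion can be read from the presentation diagram: the group is coherent exactly when no infinite visual subgroup has positive Euler characteristic. Along the way we show that every free-by-polycyclic group is coherent.
\end{abstract}

\section{Introduction}\label{Intro}

A group is {\it coherent} if each of its finitely generated subgroups is finitely presented. Scott \cite{Sc} proved that 3-manifold groups are coherent, and Feighn-Handel \cite{FH} did the same for free-by-cyclic groups. Droms \cite{Dr} showed that a right-angled Artin group is coherent exactly when its graph is chordal. By Servatius-Droms-Servatius \cite{SDS}, these are also the right-angled Artin groups with free commutator subgroup.

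It has been harder to say which Coxeter groups are coherent. Sufficient conditions were given by McCammond-Wise \cite{MW} and Varghese \cite{V}. Jankiewicz-Wise \cite{JW} constructed incoherent examples, and conjectured that coherence of a 2-dimensional Coxeter group is decided by the Euler characteristics of its visual subgroups. Jaikin-Zapirain and Linton \cite{JL} proved the sufficiency of this condition. Fisher, Linton and S\'anchez-Peralta \cite{FLS} proved its necessity, by showing that a finitely generated virtually RFRS group of rational cohomological dimension at most two is coherent if and only if its second $L^2$-Betti number vanishes. Both the curvature estimates of \cite{JW} and the projectivity of relation modules used in \cite{JL} are special to dimension two. To our knowledge no criterion was known in higher dimensions, even for right-angled groups.

In the right-angled case we use the visual splittings studied by Mihalik \cite{M} and Mihalik-Tschantz \cite{MT}. If $(W,S)$ is a Coxeter system, a subgroup is {\it visual} if it is generated by a subset of $S$. The virtually abelian JSJ-decomposition of \cite{M} is defined algebraically. Its vertex groups are shown to be visual by letting them act on the trees of visual splittings, and questions about the decomposition then become questions about separating subsets of a finite graph. We consider a different algebraically defined subgroup, the $L^2$-closure of an edge group. In a right-angled system this closure is again visual. It follows that in a minimal incoherent system every separating subset controls the first $L^2$-homology of the whole group, and this forces the Euler characteristic to be positive.

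We write $b_i$ for the $i^{th}$ $L^2$-Betti number. A group is {\it free-by-nilpotent} (respectively {\it free-by-polycyclic}) if it has a normal free subgroup, of any rank, with finitely generated nilpotent (respectively polycyclic) quotient. Our main theorem is the following.

\begin{theorem}\label{main}
Suppose $(W,S)$ is a finitely generated Coxeter system. Then the following are equivalent:
\begin{enumerate}
\item $W$ is coherent.
\item $W$ is virtually free-by-nilpotent.
\item $b_2(N_W(\g J))=0$ for every $J\subset S$ such that $\g J$ is finite (including $J=\emptyset$).
\end{enumerate}
If $(W,S)$ is right-angled, these are also equivalent to:
\begin{enumerate}
\item[4.] For every $T\subset S$ such that $\g T$ is infinite,
$$\chi(\g T)=\sum_{\sigma}\left(-\tfrac12\right)^{|\sigma|}\leq 0,$$
where $\sigma$ runs over the subsets of $T$ whose elements commute pairwise (including $\sigma=\emptyset$).
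\end{enumerate}
\end{theorem}

Condition 4 is a finite check on the presentation diagram. It does not characterize coherence for arbitrary Coxeter systems (example \ref{E3}), and for those we have only conditions 2 and 3. Two results obtained along the way are not about Coxeter groups. The first extends the coherence of free-by-cyclic groups.

\begin{theorem}\label{fbp}
Every free-by-polycyclic group is coherent.
\end{theorem}

\begin{theorem}\label{raag}
A finitely generated subgroup of a right-angled Artin group is coherent if and only if it is free-by-nilpotent.
\end{theorem}

Theorem \ref{fbp} is proved in section \ref{FBP}. Section \ref{Nec} shows that coherence forces the higher $L^2$-Betti numbers to vanish. In section \ref{Free} we compare the splittings along all walls to produce a free normal subgroup. This proves theorem \ref{raag} and the equivalence of conditions 1, 2 and 3. Sections \ref{Vis} and \ref{Crit} treat condition 4.

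Several of our tools adapt earlier ideas. The use of division rings to prove finite presentability comes from \cite{JL}. In dimension two, proposition \ref{nec} is due to \cite{FLS}, and we claim no priority for its method. Lemma \ref{generic} is a form of P.~Hall's generic freeness \cite{Ha}. Proposition \ref{drop} is a relative version of the dimension reduction theorems of Fisher \cite{F} and Fisher-Klinge \cite{FK}. Proposition \ref{closure} extends Jaikin-Zapirain's $L^2$-subgroup rigidity of free groups \cite{J}. Doubling along a vertex as a way to study $L^2$-homology is due to Davis-Okun \cite{DO}. All of these adaptations are proved in full below.

\section{Basic Facts and Background Results}\label{Basic}

Our reference for Coxeter groups is \cite{Da}. The {\it presentation diagram} of $(W,S)$ has vertex set $S$ and an edge between $s\neq t$ when $st$ has finite order. Suppose $S=T_1\cup T_2$, both $T_i$ are proper subsets, and no edge joins $T_1-T_2$ to $T_2-T_1$. Then
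$$W=\g{T_1}\ast_{\g{T_1\cap T_2}}\g{T_2},$$
and we call this a {\it visual splitting}. The system is {\it right-angled} if adjacent generators commute. In that case $\lk(s)$ denotes the set of neighbors of $s$, and $\st(s)=\lk(s)\cup\{s\}$. The centralizer of $s$ is $\g{\st(s)}$, and the normalizer of a finite visual subgroup $\g J$ is the visual subgroup generated by $\bigcap_{s\in J}\st(s)$.

Let $\Sigma$ be the Davis complex, with its usual simplicial structure and CAT(0) metric. The fixed set of a reflection is a {\it wall}. It is a convex subcomplex whose complement has two convex components. A {\it parabolic} subgroup is a conjugate of a visual subgroup. Each finite subgroup lies in a unique smallest parabolic subgroup, which is finite. If $P$ is finite, then $N_W(P)$ acts cocompactly on the convex subcomplex $\Sigma^P$ fixed by $P$.

Throughout, $A$ is a finitely generated right-angled Artin group and $\gamma_1=A,\gamma_2,\ldots$ is its lower central series. The groups $\gamma_c/\gamma_{c+1}$ are finitely generated free abelian, and $\bigcap\gamma_c=1$ \cite{DK}. In particular $A$ is bi-orderable. It is also virtually RFRS \cite{Ag}, and this property passes to subgroups. For a standard generator $a$, let $A_{\hat a}$ be the subgroup generated by the other standard generators. An element of $A$ {\it omits} $a$ if it is conjugate into $A_{\hat a}$.

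\begin{lemma}\label{omit}
Let $q\in A/\gamma_c$. Suppose that for each standard generator $a$, some positive power of $q$ is the image of an element omitting $a$. Then $q=1$.
\end{lemma}

\begin{proof}
Otherwise $q$ has a non-zero leading term $\xi\in\gamma_j/\gamma_{j+1}$ for some $j<c$. Every conjugate of $q^m$ has leading term $m\xi$. Let $\rho_a$ be the retraction $A\to A_{\hat a}$ killing $a$. By hypothesis $\rho_a$ fixes $m\xi$ for some $m>0$, and so it fixes $\xi$. But the composition of all the $\rho_a$ is trivial.
\end{proof}

\begin{theorem}[Haglund-Wise \cite{HW}]\label{HW}
A finitely generated Coxeter group $W$ has a torsion-free normal subgroup $G$ of finite index with the following properties. Distinct walls in one $G$-orbit are disjoint, and no element of $G$ exchanges the two sides of a wall. There is a right-angled Artin group $A$, whose standard generators are the $G$-orbits of walls, such that recording the oriented walls crossed by a gallery from $1$ to $g$ defines an embedding $G\to A$. $\square$
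\end{theorem}

So each orbit $a$ has a dual tree $\mathcal T_a$, on which $G$ acts without inversions. Its vertices are the {\it regions} into which the walls of $a$ cut $\Sigma$. If $g$ preserves a region and $w$ is a chamber of that region, then a minimal gallery from $w$ to $gw$ crosses no wall of $a$. Hence an element of $G$ that fixes a vertex of $\mathcal T_a$ omits $a$.

For a group $G$, let $\D(G)$ be the division closure of $\Q G$ in the algebra of operators affiliated to the von Neumann algebra of $G$. If $K\leq G$ then $\D(K)\subset\D(G)$. We use the following facts; see \cite{Li}, \cite{Hu}, \cite{JLA}, \cite{Co} and chapters 6 and 10 of \cite{Lu}.

\begin{enumerate}
\item[(D1)] If $G$ is bi-orderable then $\D(G)$ is a division ring. For each bi-order, it is isomorphic over $\Q G$ to the division closure of $\Q G$ in the Malcev-Neumann division ring $\Q((G))$ of series with well-ordered support. Each element of $\D(G)$ is an entry of the inverse of a square matrix over $\Q G$.

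\item[(D2)] Suppose $N$ is a bi-orderable normal subgroup of $G$ and $Q=G/N$ is virtually polycyclic. Then $\D(N)\otimes_{\Q N}\Q G$ is a Noetherian crossed product $\D(N)\ast Q$, and a domain if $Q$ is poly-$\Z$. Its classical ring of quotients is $\D(G)$, which is semisimple and flat over it.

\item[(D3)] For $G$ as in (D2), $\D(G)$-modules have an additive dimension, with $\dim\D(G)=1$, which vanishes only on the zero module. For $K\leq G$ we have $b_i(K)=\dim H_i(K;\D(G))$. These numbers are multiplied by the index on passing to a subgroup of finite index, and $b_0(K)=1/|K|$. If $K$ virtually has a finite classifying space, then $\chi(K)=\sum(-1)^ib_i(K)$.

\item[(D4)] If $F$ is free, then submodules of free $\Q F$-modules are free. An $m\times n$ matrix over $\Q F$ of rank $r$ over $\D(F)$ is the product of an $m\times r$ and an $r\times n$ matrix over $\Q F$ (see also \cite{Le}).
\end{enumerate}

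Modules are left modules unless they occur as coefficients of homology. We write $\cd$ for cohomological dimension over $\Q$, and $I(G/K)$ for the kernel of the augmentation $\Q[G/K]\to\Q$. We abbreviate $I(G/1)$ to $I(G)$.

\begin{lemma}\label{tor}
Suppose $F$ is a free normal subgroup of $G$ and $Q=G/F$ is virtually polycyclic. For each $\Q G$-module $M$,
$$\Tor_i^{\Q G}(\D(G),M)=\D(G)\otimes_{\D(F)\ast Q}\Tor_i^{\Q F}(\D(F),M).$$
In particular, $b_i(K)=0$ for all $K\leq G$ and all $i\geq2$.
\end{lemma}

\begin{proof}
The formula follows from (D2) and Shapiro's lemma. By (D4), the right side vanishes for $i\geq 2$. Take $M=\Q[G/K]$.
\end{proof}

Let $F$ be free. Call a $\Q F$-module $M$ {\it torsion-free} if every $r\times r$ matrix over $\Q F$ that is invertible over $\D(F)$ acts injectively on the columns $M^r$. Submodules of $\D(F)$-vector spaces are torsion-free.

\begin{lemma}\label{tf}
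If $M$ is torsion-free then $\Tor_1^{\Q F}(\D(F),M)=0$.
\end{lemma}

\begin{proof}
Write $M=P/K$ with $P$ free, so that $K$ is free. If the lemma fails, some $m$ elements of a basis of $K$ span a subspace of dimension $r<m$ in $\D(F)\otimes P$. By (D4), the matrix having these elements as rows is $YZ$, where $Z$ has $r$ rows. The matrix $Y$ has an $r\times r$ submatrix $Y_0$ that is invertible over $\D(F)$. The rows of $Z$ define $z\in M^r$ with $Y_0z=0$. So $z=0$, and the rows of $Z$ lie in $K$. Then a direct summand of $K$ of rank $m$ lies in a submodule with $r$ generators, which is impossible.
\end{proof}

\section{Free-by-Polycyclic Groups}\label{FBP}

In this section $F$ is a free normal subgroup of $G$, the quotient $Q=G/F$ is poly-$\Z$, and $\D=\D(F)$. Unmarked tensor products and Tor groups are over $\Q F$. If $M$ is a $\Q G$-module then $\D\otimes M$ is a module over $\D\ast Q$.

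Call $M$ {\it admissible} if $\Tor_1(\D,M)=0$. Direct limits of admissible modules are admissible. Since $\Tor_2$ vanishes, so are submodules. If $M$ is admissible and $M'\subset M$, then $M/M'$ is admissible exactly when $\D\otimes M'\to\D\otimes M$ is injective.

\begin{proposition}\label{fp}
Every finitely generated admissible $\Q G$-module $M$ is finitely presented.
\end{proposition}

\begin{proof}
We induct on the Hirsch length of $Q$. Suppose $Q=1$ and $M=(\Q F)^n/K$. Then $K$ is free and $\D\otimes K$ embeds in $\D^n$, so $K$ has finite rank.

Otherwise write $G=G'\rtimes\g t$ with $F\leq G'$. Put $R=\Q G'$ and $\Lambda=\D\ast(G'/F)$. Choose a finitely generated $R$-submodule $M_0$ that generates $M$, and put $M_j=\sum_{i=0}^jt^iM_0$. Let $V_j$ be the image of $\D\otimes M_j$ in $V=\D\otimes M$. Multiplication by $t$ gives surjections $V_j/V_{j-1}\to V_{j+1}/V_j$. Since $\Lambda$ is Noetherian, there is $m\geq1$ such that these are bijective for $j\geq m$. That is,
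$$V_j\cap tV_j=tV_{j-1}\qquad(j\geq m).\eqno(1)$$
We first improve the filtration $M_j$.

\medskip
\noindent(i) There is a finitely generated $R$-submodule $B_0\supset M_m$ such that $\D\otimes B_0\to V$ is injective with image $V_m$.
\medskip

The kernel of $\D\otimes M_m\to V$ is finitely generated over $\Lambda$. So it dies in $\D\otimes M'$ for some finitely generated $R$-submodule $M'\supset M_m$ of $M$. Hence the image $U$ of $\D\otimes M_m$ in $\D\otimes M'$ maps isomorphically onto $V_m$. Let $B_0$ be the kernel of the natural map $M'\to\D\otimes(M'/M_m)$. Then $M'/B_0$ lies in a $\D$-vector space, so it is admissible by lemma \ref{tf}. By induction it is finitely presented over $R$, and so $B_0$ is finitely generated. Admissibility of $M'/B_0$ also shows that $\D\otimes B_0$ embeds in $\D\otimes M'$. Its image is $U$, by the definition of $B_0$. So (i) is proved.

Put $B_j=\sum_{i=0}^jt^iB_0$. Then $B_j\supset M_{m+j}$, and $\D\otimes B_j$ has image $V_{m+j}$ in $V$.

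\medskip
\noindent(ii) The map $\D\otimes B_j\to V$ is injective for all $j$.
\medskip

Assume this for $j$. Addition $B_j\oplus tB_j\to B_{j+1}$ is onto and kills $(tx,-tx)$ for $x\in M_{m+j-1}$. So we get a surjection $V_{m+j}\oplus tV_{m+j}\to\D\otimes B_{j+1}$ that kills $(tx,-tx)$ for $x\in V_{m+j-1}$. By (1), these pairs form the whole kernel of the composite map to $V$. This proves (ii).

By (ii), the finitely generated $R$-modules $E_j=t^{-j}B_j/t^{-j}B_{j-1}$ are admissible. Inclusion induces surjections $E_1\to E_2\to\cdots$. Their direct limit is finitely generated and admissible, and so it is finitely presented by induction. Hence there is $k$ such that $E_j\to E_{j+1}$ is bijective for all $j\geq k$. Consider the complex
$$\Q G\otimes_RB_{k-1}\longrightarrow\Q G\otimes_RB_k\longrightarrow M\longrightarrow0,$$
where the first map is $1\otimes x\mapsto1\otimes x-t^{-1}\otimes tx$. Suppose $\sum_{i=0}^lt^i\otimes x_i$ maps to zero in $M$, with $x_i\in B_k$ and $l>0$. Then $t^lx_l\in B_{k+l-1}$. Since $E_k\to E_{k+l}$ is injective, $x_l\in B_{k-1}$. So modulo the image of the first map we can decrease $l$. If $l=0$ then $x_0=0$. Every element of the middle term has this form after multiplication by a power of $t$, and so the complex is exact. As $B_k$ is finitely presented over $R$ and $B_{k-1}$ is finitely generated, $M$ is finitely presented.
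\end{proof}

\noindent{\bf Proof of theorem \ref{fbp}:} Coherence passes to overgroups of finite index, and the class of free-by-(poly-$\Z$) groups is closed under subgroups. So it suffices to show that $G$ as above is finitely presented if it is finitely generated. We induct on the Hirsch length of $Q$, the case $Q=1$ being clear.

The module $I(G)$ is finitely generated and is free over $\Q F$. By proposition \ref{fp}, $G$ is of type $FP_2$ over $\Q$. Theorem A of Bieri-Strebel \cite{BS} states that such a group, given an epimorphism to $\Z$, is an HNN extension whose base and associated subgroups are finitely generated and lie in the kernel. Apply this to an epimorphism $G\to Q\to\Z$. The base is finitely presented by induction, and hence so is $G$. $\Box$

\section{$L^2$-Betti Numbers of Coherent Groups}\label{Nec}

The next lemma is the hierarchy argument of \cite{JL}.

\begin{lemma}\label{FP}
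A finitely generated coherent subgroup $G$ of $A$ is of type $FP_\infty$.
\end{lemma}

\begin{proof}
We induct on the number of standard generators. The group $A$ is an HNN extension of $A_{\hat a}$, and $G$ is a finitely presented group acting on its Bass-Serre tree. By Dunwoody's resolution theorem (\cite{DD}, section VI.4), $G$ is the fundamental group of a finite graph of finitely generated groups, each of which fixes a vertex of this tree. These groups are coherent and conjugate into $A_{\hat a}$. So they are of type $FP_\infty$, and then so is $G$.
\end{proof}

If $\psi:G\to\Z$ is onto, $\psi(t)=1$ and $N=\ker\psi$, the {\it Novikov ring} $\widehat{\Q G}^\psi$ consists of the series $\sum_{j\geq j_0}t^jx_j$ with $x_j\in\Q N$. The following is theorem 5.2 of Kielak \cite{K}, applied to a complex with two terms.

\begin{theorem}\label{Kielak}
Suppose $G$ is a non-trivial finitely generated RFRS group, and $X$ is a square matrix over $\Q G$ that is invertible over $\D(G)$. Then there are a subgroup $G'$ of finite index and an epimorphism $\psi:G'\to\Z$ such that $X$, regarded as a map of free $\Q G'$-modules, is invertible over $\widehat{\Q G'}^\psi$. $\square$
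\end{theorem}

\begin{proposition}\label{nec}
If $G\leq A$ is coherent, then $b_i(G)=0$ for all $i\geq2$.
\end{proposition}

\begin{proof}
Homology commutes with directed unions, so we may assume $G$ is finitely generated. We may also assume it is non-trivial and RFRS. By lemma \ref{FP} there is a resolution $C_*$ of $\Q$ by finitely generated free $\Q G$-modules. Let $X$ be a largest square submatrix of $\partial_i$ that is invertible over $\D(G)$. Replace $G$ by the subgroup $G'$ of theorem \ref{Kielak} and restrict scalars. Then $X$ is still such a submatrix, and it is invertible over $\mathcal N=\widehat{\Q G}^\psi$.

Choose a bi-order on $G$ that first compares values of $\psi$. The division ring $\Q((G))$ contains both $\mathcal N$ and $\D(G)$. Row and column operations over $\mathcal N$ put $\partial_i$ in block diagonal form with an identity block of the size of $X$. The other block is zero, as one sees by computing ranks over $\Q((G))$. So the $i$-cycles over $\Q((G))$ are spanned by $i$-cycles over $\mathcal N$. It now suffices to show that $H_i(G;\mathcal N)=0$.

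Let $N=\ker\psi$ and let $K\leq N$ be finitely generated. By lemma \ref{FP}, $K$ is of type $FP_\infty$, so its homology commutes with direct products of coefficients. As a right $\Q K$-module, $\mathcal N$ is a directed union of products of free modules. Hence $H_j(K;\mathcal N)=0$ for $j\geq1$. Taking the limit over $K$ gives $H_j(N;\mathcal N)=0$ for $j\geq1$. The exact sequence
$$H_i(N;\mathcal N)\to H_i(G;\mathcal N)\to H_{i-1}(N;\mathcal N)$$
finishes the proof.
\end{proof}

\section{Free Normal Subgroups}\label{Free}

For $G\leq A$ put $G^{(c)}=G\cap\gamma_c$. The quotient $G/G^{(c)}$ is finitely generated, torsion-free and nilpotent. Our goal is to recognize when some $G^{(c)}$ is free.

Suppose $N$ is a normal subgroup of $G$ and $Q=G/N$ is poly-$\Z$. Put $\D=\D(N)$ and $\Lambda=\D\ast Q$. A {\it coefficient ring} is a subring $\A$ of $\D$ that contains $\Q N$ and is invariant under conjugation by $G$. It determines a subring $\A\ast Q$ of $\Lambda$. A {\it monomial} of $\Lambda^n$ is an element $ge_i$, where $g\in G$ and $e_i$ is a standard basis vector.

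\begin{lemma}\label{generic}
Let $X$ be a submodule of $\Lambda^n$. There are a finite set $X_0\subset X$ and a set $\mathcal S$ of monomials mapping to a $\D$-basis of $\Lambda^n/X$, such that for every coefficient ring $\A$ with $X_0\subset(\A\ast Q)^n$,
$$(\A\ast Q)^n=(\A\ast Q)X_0\oplus\A\mathcal S.$$
In particular $X\cap(\A\ast Q)^n=(\A\ast Q)X_0$.
\end{lemma}

\begin{proof}
Since $X\cap\D\mathcal S=0$, the sum will automatically be direct and the last statement will follow. We induct on the Hirsch length of $Q$. If $Q=1$, let $X_0$ be a reduced echelon basis of $X$ and let $\mathcal S$ consist of the non-pivot basis vectors.

Otherwise write $G=G'\rtimes\g t$ with $N\leq G'$, and let $\Lambda'=\D\ast(G'/N)$. Then $\Lambda^n=\bigoplus_j t^j\Lambda'^n$. Well-order the exponents as $0,1,-1,2,-2,\ldots$. Let $L_j$ be the set of $y\in\Lambda'^n$ such that $X$ has an element of the form $t^jy+(\hbox{earlier terms})$. This is a $\Lambda'$-submodule. Multiplying by $t^{\pm1}$ shows that $L_1\subset L_2\subset\cdots$ and $L_{-1}\subset L_{-2}\subset\cdots$. So there is $m\geq1$ with $L_j=L_m$ and $L_{-j}=L_{-m}$ for all $j\geq m$.

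By induction, each $L_j$ with $|j|\leq m$ has a finite subset $Y_j$ and a set of monomials $\mathcal S_j$ as in the statement. For $|j|>m$ use the sets belonging to $L_m$ or $L_{-m}$. For $|j|\leq m$ and $y\in Y_j$, choose an element of $X$ with leading term $t^jy$, and let $X_0$ consist of these elements. Put $\mathcal S=\bigcup_j t^j\mathcal S_j$. Comparing leading terms shows that $\mathcal S$ is independent over $\D$ modulo $X$.

For every $j$ and $y\in Y_j$, the term $t^jy$ is the leading term of an element of $\g tX_0$. So the leading term of any element of $(\A\ast Q)^n$ can be removed by subtracting an element of $(\A\ast Q)X_0+\A\mathcal S$. This process terminates, which gives the required decomposition. Taking $\A=\D$ shows that $\mathcal S$ spans $\Lambda^n/X$.
\end{proof}

\begin{proposition}\label{drop}
Suppose $G\leq A$ is of type $FP_\infty$, $N=G^{(c)}$, $n\geq2$, $\cd N\leq n$ and $b_n(N)=0$. Then $\cd G^{(d)}\leq n-1$ for some $d\geq c$.
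\end{proposition}

\begin{proof}
We keep the notation above, and first show:

\medskip
\noindent(i) There is a finite set $E\subset\D$ such that $H^n(N;M)=0$ whenever $M$ is a module over a coefficient ring containing $E$.
\medskip

Let $C_*$ be a resolution of $\Q$ by finitely generated free $\Q G$-modules. The complex $\D\otimes_{\Q N}C_*$ of free $\Lambda$-modules is exact in degree $n$. Apply lemma \ref{generic} to the images of $\partial_{n+1}$ and of $\partial_n$ in this complex. Let $E$ contain the coefficients of the elements of the two finite sets $X_0$, and of one preimage of each such element. Suppose $\A\supset E$. By the lemma, $\A\otimes_{\Q N}C_*$ is exact in degree $n$, and the image of $\partial_n$ in it is a direct summand as an $\A$-module. So every $\A$-linear $n$-cocycle is a coboundary. This proves (i).

Choose elements $u_1,u_2,\ldots$ of $G$ that list in turn a basis of $G^{(1)}/G^{(2)}$, a basis of $G^{(2)}/G^{(3)}$, and so on. Each element of $G/G^{(d)}$ is uniquely a product $u_1^{a_1}\cdots u_h^{a_h}$, where $h=h(d)$. For a sequence of signs $\epsilon=(\epsilon_i)$, declare $g\in G$ to be positive if $\epsilon_ia_i>0$ for its first non-zero exponent $a_i$. This is a bi-order on $G$. It induces a bi-order on each $G/G^{(d)}$, which is lexicographic in the numbers $\epsilon_ia_i$.

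Embed $\D(G)$ in the corresponding ring $\Q((G))$ by (D1). For $d\geq c$, let $R_{\epsilon,d}$ be the set of series in $\Q((N))$ whose support meets each coset of $G^{(d)}$ in a finite set. This is the Malcev-Neumann ring of the ordered group $N/G^{(d)}$ with coefficients in $\Q G^{(d)}$. It is invariant under conjugation by $G$, it increases with $d$, and as a ring of formal series it depends only on $\epsilon_1,\ldots,\epsilon_{h(d)}$.

\medskip
\noindent(ii) There is $d$ such that $E\subset R_{\epsilon,d}$ for all $\epsilon$.
\medskip

Fix $\epsilon$. A non-zero element of $R_{\epsilon,d}$ has the form $\lambda g(1-y)$, where $\lambda\in\Q$, $g\in N$ and $y$ has positive support. This support meets $G^{(d)}$ in a finite set, so it misses $G^{(d')}$ for some $d'\geq d$. Then $\sum_i y^i$ belongs to $R_{\epsilon,d'}$. Thus $\bigcup_dR_{\epsilon,d}$ is a division ring, and so it contains $\D$.

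By (D1) there is a square matrix $X$ over $\Q N$ whose inverse over $\D$ has the elements of $E$ among its entries. The sets $\{\epsilon: X\hbox{ is invertible over }R_{\epsilon,d}\}$ are open, increase with $d$, and cover the compact space of sign sequences. So one of them is the whole space. This proves (ii).

Let $L$ be a $\Q G^{(d)}$-module. The coinduced $N$-module is $\widehat L=\prod g\otimes L$, where $g$ runs over coset representatives for $N/G^{(d)}$. Let $L_\epsilon$ be the submodule of elements whose support is well-ordered for $\epsilon$. This is a module over $R_{\epsilon,d}$, and hence over the coefficient ring $\D\cap R_{\epsilon,d}$. By (i) and (ii), $H^n(N;L_\epsilon)=0$. Each orthant $\{\epsilon_ia_i\geq0\hbox{ for all }i\}$ is well-ordered for $\epsilon$, so $\widehat L$ is the sum of finitely many $L_\epsilon$. Since $\cd N\leq n$, the functor $H^n(N;-)$ is right exact. Therefore $H^n(G^{(d)};L)=H^n(N;\widehat L)=0$. As $\cd G^{(d)}\leq n$ and $L$ is arbitrary, we are done.
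\end{proof}

\begin{corollary}\label{free}
Suppose $G\leq A$ is of type $FP_\infty$, and $b_i(G^{(c)})=0$ for all $c$ and all $i\geq2$. Then $G$ is free-by-nilpotent.
\end{corollary}

\begin{proof}
We have $\cd G\leq\cd A<\infty$. Repeated use of proposition \ref{drop} gives $\cd G^{(d)}\leq1$ for some $d$. A torsion-free group with this property is free, by Dunwoody \cite{Du}.
\end{proof}

Theorem \ref{raag} follows from lemma \ref{FP}, proposition \ref{nec}, corollary \ref{free} and theorem \ref{fbp}.

To obtain a finite criterion, we must pass from $b_2(G)=0$ to $b_2(G^{(c)})=0$. Each splitting of $G$ places the obstruction in an edge group. Comparing one splitting for each generator of $A$ shows that there is no room for it.

\begin{proposition}\label{combine}
Suppose $G\leq A$ is of type $FP_\infty$ and $b_2(G)=0$. Suppose that for each standard generator $a$, either
\begin{enumerate}
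\item every element of $G$ omits $a$, or
\item $G$ acts without inversions on a tree whose vertex stabilizers are free-by-polycyclic and consist of elements omitting $a$.
\end{enumerate}
Then $G$ is free-by-nilpotent.
\end{proposition}

\begin{proof}
If the first alternative holds for all $a$, then $G$ is trivial by lemma \ref{omit}. So assume $G$ acts on at least one tree as in the second. Let $N=G^{(c)}$. By lemma \ref{tor} and the Mayer-Vietoris sequence for the action of $N$ on this tree, $b_i(N)=0$ for $i\geq3$. By corollary \ref{free}, it remains to show that
$$X=H_2(N;\D(N))=H_2(G;\Lambda)$$
is zero, where $Q=G/N$ and $\Lambda=\D(N)\ast Q$. Suppose it is not.

For $P\leq Q$ put $\Lambda_P=\D(N)\ast P$, an Ore domain. Call an element of a module {\it $P$-torsion} if it is killed by a non-zero element of $\Lambda_P$. Such elements form a $\Lambda_P$-submodule. By (D2), $\D(G)\otimes_\Lambda X=H_2(G;\D(G))=0$, so every element of $X$ is $Q$-torsion. Choose $P$ of least Hirsch length such that $X$ has a non-zero $P$-torsion element. As $\D(N)$ is a division ring, $P\neq1$.

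\medskip
\noindent(i) If $P'$ has infinite index in $P$, there is $P''\leq P$ of smaller Hirsch length such that every $P$-torsion element of a module $Z=\Lambda_P\otimes_{\Lambda_{P'}}Y$ is $P''$-torsion.
\medskip

Since $P$ is finitely generated and nilpotent, $P'$ lies in the kernel $P''$ of an epimorphism $P\to\Z$. This epimorphism grades $\Lambda_P$ and $Z$. The $P''$-torsion elements form a graded $\Lambda_P$-submodule. The quotient by this submodule has no non-zero $P$-torsion element, as one sees by multiplying top components. So (i) is proved.

Now let $a$ satisfy the second alternative. Write $G_v$ and $G_e$ for representative vertex and edge stabilizers, and $Q_e$ for the image of $G_e$ in $Q$. By Shapiro's lemma, $H_2(G_v;\Lambda)$ is a direct sum of copies of $H_2(N\cap G_v;\D(N))$. It vanishes by lemma \ref{tor}. So the Mayer-Vietoris sequence embeds $X$ in
$$\bigoplus_eH_1(G_e;\Lambda)=\bigoplus_e\Lambda\otimes_{\Lambda_{Q_e}}H_1(G_e;\Lambda_{Q_e}).$$
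As a $\Lambda_P$-module this is a direct sum of modules induced from subgroups $P'=P\cap qQ_eq^{-1}$, with $q\in Q$. Choose a non-zero $P$-torsion element $x\in X$ with as few non-zero components in this sum as possible. An element of $\Lambda_P$ that kills one non-zero component of $x$ then kills $x$. By (i) and the choice of $P$, the subgroup $P'$ belonging to such a component has finite index in $P$. Hence each element of $P$ has a positive power that is the image of an element omitting $a$.

The last statement is trivially true when $a$ satisfies the first alternative. So lemma \ref{omit} gives $P=1$, a contradiction.
\end{proof}

\begin{theorem}\label{general}
Conditions 1, 2 and 3 of theorem \ref{main} are equivalent.
\end{theorem}

\begin{proof}
Let $G\leq A$ be as in theorem \ref{HW}. Condition 1 implies condition 3 by proposition \ref{nec}, applied to $G\cap N_W(\g J)$. Condition 2 implies condition 1 by theorem \ref{fbp}.

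Assume condition 3. For a finite parabolic subgroup $P$ put $G_P=G\cap N_W(P)$, so that $b_2(G_P)=0$. We show by downward induction on $|P|$ that $G_P$ is free-by-nilpotent. The case $P=1$ is condition 2.

A {\it piece} is a non-empty intersection $Y$ of $\Sigma^P$ with a family of open regions, at most one for each orbit $a$. Its {\it group} $K$ is the subgroup of $G_P$ preserving each of these regions. The set $Y$ is a convex union of open simplices. An element of $G_P$ carrying one of these simplices to another lies in $K$. So $K$ acts freely and cocompactly on the contractible complex $\overline Y$, and $K$ is of type $FP_\infty$.

We claim that the group $K$ of a piece is free-by-nilpotent if $b_2(K)=0$. This suffices, since $\Sigma^P$ is a piece with group $G_P$. We prove the claim by induction on the number of orbits $a$ such that $K$ fixes no vertex of $\mathcal T_a$.

If $K$ fixes a vertex of $\mathcal T_a$, then every element of $K$ omits $a$. Suppose it fixes no vertex. Then $Y$ lies in no wall of $a$, since $K$ would preserve that wall. By convexity, the open regions of $a$ that meet $Y$ are the vertices of a $K$-invariant subtree, whose edges are walls that meet $Y$.

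Let $r$ be the reflection in such a wall. It fixes a point of $\Sigma^P$ but does not fix $Y$. So the smallest parabolic subgroup $P'$ containing $P$ and $r$ is finite and strictly larger than $P$. The stabilizer of the wall in $K$ centralizes $r$, so it lies in $G_{P'}$. By the outer induction and lemma \ref{tor}, each edge stabilizer $K_e$ of the subtree has $b_2(K_e)=0$. The exact sequence
$$\bigoplus_eH_2(K_e;\D(K))\to\bigoplus_vH_2(K_v;\D(K))\to H_2(K;\D(K))$$
gives $b_2(K_v)=0$ for each vertex stabilizer $K_v$. But $K_v$ is the group of a piece, and it fixes a vertex in more of the trees than $K$ does. So it is free-by-nilpotent by the inner induction, and its elements omit $a$. Proposition \ref{combine} now proves the claim.
\end{proof}

\section{Visual Closures}\label{Vis}

In the last two sections $(W,S)$ is right-angled and $\D=\D(W)$. By a {\it cocycle} on a subgroup $G\leq W$ we mean a map $c$ from $G$ to a $\D$-module such that $c(gh)=c(g)+gc(h)$.

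Let $K\leq G$ and put $V(G,K)=\D\otimes_{\Q G}I(G/K)$. The cocycles on $G$ that vanish on $K$ all factor through the {\it universal} one,
$$c:G\to V(G,K),\qquad c(g)=1\otimes(gK-K).$$
The {\it closure} of $K$ in $G$ is the subgroup $\{g\in G:c(g)=0\}$. We say $K$ is {\it dense} in $G$ if its closure is $G$, or equivalently $V(G,K)=0$. Observe:
\begin{enumerate}
\item Density is preserved by conjugating both groups by an element of $W$, and by enlarging $K$ within $G$.
\item If $K$ is dense in each of several subgroups, it is dense in the subgroup they generate.
\item The dimension of $V(G,1)$ is $1+b_1(G)-b_0(G)$, and is at most the number of generators of $G$. If $K$ is dense in $G$, then $V(K,1)$ maps onto $V(G,1)$. So if $G$ is infinite, then $K$ is infinite and $b_1(G)\leq b_1(K)$.
\end{enumerate}

\begin{proposition}\label{closure}
Suppose $G\leq W$ is virtually free-by-polycyclic, and $P$ is the closure of $K$ in $G$. Then $K$ is dense in $P$, and $H_1(P;\D)\to H_1(G;\D)$ is injective.
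\end{proposition}

\begin{proof}
Let $F$ be a free normal subgroup of $G$ with virtually polycyclic quotient. Let $c:G\to V$ be the universal cocycle.

\medskip
\noindent(i) For every $\Q F$-module $U$, the module $V\otimes_\Q U$ with the diagonal action is torsion-free.
\medskip

Since $V$ is a vector space over $\D(F)\subset\Q((F))$, it suffices to treat $\Q((F))\otimes_\Q U$. Let $U((F))$ be the $\Q((F))$-vector space of series $\sum g\otimes u_g$ with well-ordered support, where $F$ acts on the first factor only. The map $(\sum\lambda_gg)\otimes u\mapsto\sum g\otimes\lambda_gg^{-1}u$ is an $F$-equivariant embedding into $U((F))$. This proves (i).

\medskip
\noindent(ii) $I(G/P)$ is torsion-free over $\Q F$.
\medskip

The cocycle $c$ induces an injection $G/P\to V$. For $k\geq0$ define a linear map $\theta_k:\Q[G/P]\to V^{\otimes k}$ by $gP\mapsto c(g)^{\otimes k}$, the tensor power being over $\Q$. Put $M_k=\bigcap_{j\leq k}\ker\theta_j$, so that $M_0=I(G/P)$. By the cocycle identity, $\theta_k(gm)-g\theta_k(m)$ is a linear function of $\theta_0(m),\ldots,\theta_{k-1}(m)$. So the $M_k$ are submodules, and $\theta_k$ embeds $M_{k-1}/M_k$ equivariantly in $V^{\otimes k}$. By (i), these quotients are torsion-free.

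Any finite set of points of $V$ is separated by a single $\Q$-linear functional. The Vandermonde determinant then shows that $\bigcap M_k=0$. A column over $M_0$ that is killed by a matrix invertible over $\D(F)$ lies in every $M_k$, and so it is zero. This proves (ii).

By lemmas \ref{tf} and \ref{tor}, and since $\D$ is flat over the semisimple ring $\D(G)$, we get $\Tor_1^{\Q G}(\D,I(G/P))=0$. This group maps onto the kernel of $H_1(P;\D)\to H_1(G;\D)$, so that kernel is zero. The exact sequence
$$0\to\Q G\otimes_{\Q P}I(P/K)\to I(G/K)\to I(G/P)\to0$$
now shows that $V(P,K)$ embeds in $V(G,K)$. This embedding is the zero map, as $c$ vanishes on $P$. So $V(P,K)=0$.
\end{proof}

The definition of closure makes no reference to $S$. As with the vertex groups in \cite{M}, its action on the trees of visual splittings shows that it is visual.

\begin{theorem}\label{visual}
Suppose $C\subset T\subset S$ and $\g T$ is virtually free-by-polycyclic. Then the closure $P$ of $\g C$ in $\g T$ is generated by a subset of $T$.
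\end{theorem}

\begin{proof}
Let $c:\g T\to V$ be the universal cocycle. The formula $g\cdot x=gx+c(g)$ defines an affine action of $\g T$ on $V$, and $P$ is the stabilizer of $0$. An infinite subgroup fixes at most one point of $V$. Indeed, it contains an element $g$ of infinite order, and $g-1$ is invertible in $\D$.

Let $g\in P$ be non-trivial and let $s$ be the first letter of a geodesic word for $g$. We show that $s\in P$. Then $sg$ is a shorter element of $P$, and the theorem follows by induction on length.

We may assume $s\notin C$. Consider the tree dual to the walls of the conjugates of $s$ in $\g T$. When $T\not\subset\st(s)$, its barycentric subdivision is the Bass-Serre tree of the visual splitting of $\g T$ over $\g{\lk(s)\cap T}$. Let $o$ be the vertex containing the identity chamber, and let $e$ be the edge given by the wall of $s$. Then $\g C$ fixes $o$, the edge $e$ separates $o$ from $go$, and the stabilizer $P_e$ of $e$ in $P$ centralizes $s$.

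Suppose $P_e$ is finite. To $p\in P$ assign the oriented path from $o$ to $po$, regarded as a rational 1-chain, and discard the edges outside the $P$-orbit of $e$. This assignment satisfies the cocycle identity, vanishes on $\g C$, and is non-zero at $g$. Its values lie in the $\Q P$-module spanned by the orbit of $e$. That module is isomorphic to the left ideal of $\Q P\subset\D$ generated by $\sum_{p\in P_e}\pm p$, where the sign records whether $p$ inverts $e$. So $\g C$ is not dense in $P$, contrary to proposition \ref{closure}.

Hence $P_e$ is infinite. It fixes $0$, and it fixes $s\cdot0$ because it centralizes $s$. So $s\cdot0=0$ and $s\in P$.
\end{proof}

\section{Critical Systems}\label{Crit}

A right-angled system $(W,S)$ is {\it critical} if $b_2(W)>0$ but $b_2(\g T)=0$ for every proper subset $T$ of $S$. In a right-angled system, normalizers of finite visual subgroups are visual. So by theorem \ref{general}, each proper visual subgroup of a critical system is virtually free-by-nilpotent. Lemma \ref{tor} then gives:

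\medskip
\noindent$(\ast)$ If $K$ is conjugate into a proper visual subgroup of a critical system, then $b_i(K)=0$ for all $i\geq2$.
\medskip

No generator $x$ of a critical system is adjacent to all the others, since $\g{S-\{x\}}$ would then have index 2 in $W$. So for each $x\in S$ there is a visual splitting
$$W=\g{S-\{x\}}\ast_{\g{\lk(x)}}\g{\st(x)}.\eqno(2)$$

\begin{lemma}\label{dense}
Suppose $(W,S)$ is critical and $W=\g{T_1}\ast_{\g C}\g{T_2}$ is a visual splitting. Then $\g C$ is dense in $\g{T_1}$ and in $\g{T_2}$.
\end{lemma}

\begin{proof}
By theorem \ref{visual}, the closure of $\g C$ in $\g{T_i}$ is $\g{C_i}$ for some $C_i$ with $C\subset C_i\subset T_i$. By $(\ast)$ and the Mayer-Vietoris sequence, $H_2(W;\D)$ is the kernel of
$$H_1(\g C;\D)\to H_1(\g{T_1};\D)\oplus H_1(\g{T_2};\D).$$
By proposition \ref{closure}, this kernel is unchanged if each $T_i$ is replaced by $C_i$. So it is also $H_2(\g{C_1\cup C_2};\D)$. As the system is critical, $C_1\cup C_2=S$. Hence $C_i=T_i$.
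\end{proof}

Applying the lemma to (2) shows that $\g{\lk(x)}$ is dense in $W$. So in a critical system,
$$b_1(W)\leq|\lk(x)|\qquad\hbox{for every }x\in S.\eqno(3)$$

\begin{lemma}\label{double}
Suppose $(W,S)$ is critical and $x\in S$. Then there are a critical system $(W',U)$ and $x'\in U$ such that $b_1(W')\geq2b_1(W)$ and $|\lk(x')|\leq|\lk(x)|$.
\end{lemma}

\begin{proof}
Choose $v\in S-\st(x)$ and put $S_0=S-\{v\}$. The homomorphism $W\to\Z_2$ that is non-trivial only on the generator $v$ has kernel
$$W_0=\g{S_0}\ast_{\g{\lk(v)}}\g{vS_0v}.$$
This is a right-angled Coxeter group with generating set $S_0\cup vS_0v$, and $S_0\cap vS_0v=\lk(v)$. Since $b_2(W_0)=2b_2(W)>0$, there is a minimal $U\subset S_0\cup vS_0v$ with $b_2(\g U)>0$. Put $W'=\g U$. Then $(W',U)$ is critical.

Let $T_1=U\cap S_0$, $T_2=vUv\cap S_0$ and $C=U\cap\lk(v)$. Thus $U=T_1\cup vT_2v$ and $T_1\cap vT_2v=C$. By $(\ast)$, $W'$ is not conjugate into a proper visual subgroup of $W$. This has two consequences. First, $W'\leq\g{T_1\cup T_2\cup\{v\}}$ gives $T_1\cup T_2=S_0$. Second, neither $T_1$ nor $vT_2v$ is all of $U$. So
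$$W'=\g{T_1}\ast_{\g C}\g{vT_2v}$$
is a visual splitting of a critical system.

By lemma \ref{dense}, $\g C$ is dense in $\g{T_1}$ and in $\g{vT_2v}$. Since $v$ centralizes $\g C$, it is also dense in $\g{vT_1v}$ and in $\g{T_2}$. These four groups generate $W_0$. Hence $\g C$ is dense in $W_0$, and so is $W'$. Therefore $b_1(W')\geq b_1(W_0)=2b_1(W)$.

Finally $x\in T_1\cup T_2$, so $U$ contains $x$ or $vxv$. Call this element $x'$. As $x\notin\lk(v)$, the neighbors of $x'$ lie in $\lk(x)$ or in $v\lk(x)v$ respectively.
\end{proof}

\begin{theorem}\label{critical}
If $(W,S)$ is critical, then $b_1(W)=0$ and $\chi(W)>0$.
\end{theorem}

\begin{proof}
Fix $x\in S$. Apply lemma \ref{double} $n$ times, and then apply (3) to the resulting system. This gives $2^nb_1(W)\leq|\lk(x)|$ for every $n$, so $b_1(W)=0$. As $W$ is infinite, $b_0(W)=0$. By $(\ast)$ and the Mayer-Vietoris sequence for (2), $b_i(W)=0$ for $i\geq3$. Hence $\chi(W)=b_2(W)>0$.
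\end{proof}

\noindent{\bf Proof of theorem \ref{main}:} By theorem \ref{general}, only condition 4 remains. The displayed sum is the standard formula for the Euler characteristic of a right-angled Coxeter group \cite{Da}. If condition 2 holds and $\g T$ is infinite, lemma \ref{tor} gives $\chi(\g T)=-b_1(\g T)\leq0$. If condition 3 fails, then $b_2(\g T)>0$ for some $T\subset S$. A minimal such $T$ is critical. So $\g T$ is infinite, and $\chi(\g T)>0$ by theorem \ref{critical}. $\Box$

\begin{example}\label{E1}
Suppose the presentation diagram of a right-angled system is the 1-skeleton of a flag triangulation $L$ of a closed surface. Then $\chi(W)=1-\chi(L)/2$, so $W$ is incoherent unless $L$ is a sphere. If $L$ is a sphere, then $W$ is virtually a closed 3-manifold group and is coherent by \cite{Sc}. If instead $L$ is a flag 3-sphere with $f_0$ vertices and $f_1$ edges, then $16\chi(W)=f_1-5f_0+16$. So $W$ is incoherent whenever $f_1>5f_0-16$.
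\end{example}

\begin{example}\label{E2}
Let $T$ be the vertex set of a flag 2-sphere with five pairwise non-adjacent vertices $c_1,\ldots,c_5$. Add a pentagon with vertices $y_1,\ldots,y_5$, join $y_i$ to $c_i$, and let $W$ be the resulting right-angled group. It contains a closed 3-manifold group with infinite index, and the two parts of the diagram meet in a set that generates a non-amenable group.

Suppose $U\subset S$ contains $k$ of the $y_i$. At most $2k$ edges of $U$ meet these vertices, and none of them lies in a triangle. So $\chi(\g U)\leq\chi(\g{U\cap T})$. If $\g{U\cap T}$ is infinite, this is at most zero by example \ref{E1} and theorem \ref{main}. Otherwise $U$ contains at most one $c_i$. Then $\g U$ is built from finite groups and visual subgroups of the pentagon group by amalgamations over finite groups. So it is coherent, and has non-positive Euler characteristic if it is infinite. Thus condition 4 holds and $W$ is coherent.
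\end{example}

\begin{example}\label{E3}
Let $W$ be the reflection group of a Coxeter simplex of finite volume in $\mathbb H^5$. Its proper visual subgroups are finite or Euclidean, and $\chi(W)=0$. So every infinite visual subgroup has Euler characteristic zero. But the centralizer of a reflection acts on its mirror as a lattice in $\mathbb H^4$, and so it has positive second $L^2$-Betti number. By condition 3, $W$ is incoherent. Hence the inequalities $\chi(\g T)\leq0$ do not imply coherence for arbitrary Coxeter systems.
\end{example}

\end{document}
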